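# A toral diffeomorphism whose rotation set is a round disk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a diffeomorphism of the two-dimensional torus, isotopic to the identity and of class $C^{1+\alpha}$ for some $\alpha>0$, whose rotation set is the closed unit disk.

## Introduction.

For a torus homeomorphism isotopic to the identity, the average displacements of long orbit segments accumulate on a compact convex subset of the plane, the rotation set ([MZ]). Which convex sets arise is one of the basic problems of the subject. Kwapisz realized all rational polygons ([K1]), and then built a $C^1$-diffeomorphism whose rotation set has infinitely many extreme points ([K2]). Boyland, de Carvalho and Hall found further shapes, with totally irrational extreme points ([BCH]). Le Calvez and Tal showed that some convex sets do not occur ([LT]).

The published examples all have countably many extreme points. The standard test case for going further is the round disk. Whether it is a rotation set, even of a homeomorphism, is listed as open in [JKT, §7.4], [GT] and [BK]; see also [PBC]. We show that it is the rotation set of a diffeomorphism, and so of a map with finite topological entropy. Our Hölder exponent is small, and we do not obtain a $C^2$ example.

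The construction goes roughly as follows. We work with flows on the three-torus, where the disk becomes a quadratic cone in homology. Rational points cut the circle into Farey arcs. Each arc lies in a triangle spanned by a basis $(A,B,C)$ of ${\bf Z}^3$, whose apex $C$ is outside the disk. To such a triangle we attach a *junction*: a small transversal disk from which three bundles of orbits return in the classes $A$, $B$ and $C$, while all other returns obey one-sided inequalities. By changing the way orbits cross a junction we can imitate a large class of flows on a model three-torus. This is explained in Section 2.

In Section 3 we build one particular model. It replaces a junction by infinitely many junctions, attached to the smaller triangles that accumulate at $A$, and it removes the rest of the old triangle. Repeating this forever leaves exactly the disk.

The main difficulty is regularity. Each change has size one at the scale of its junction, and becomes small only when spread along a long stretch of orbits. That stretch cannot be longer than the period of $A$, while $A$ is a vertex of infinitely many Farey triangles. This is why we treat all triangles near $A$ at once. In the model, the orbits of the $j$-th new junction make about $j$ consecutive turns near a closed orbit of class $A$. The changes they require have cost a power of $\log j$, and are spread over these turns. Section 4 assembles the diffeomorphism.

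Several ingredients are classical. Cones of homology directions go back to Fried ([F]). Spreading a perturbation along an orbit is the principle of Denjoy's example, which is used in [K2], and of Pugh's closing lemma ([P]). Infinitely nested modifications of a surface map appear in [BF]. Avila's unpublished example of a rotation segment (see [GT]) also comes from successive approximation of the rotation set.

## Section 1: Preliminaries and the main result.

Let $F$ be a lift of a homeomorphism of ${\bf T}^2$ isotopic to the identity. Its rotation set $\rho(F)$ consists of all limits of sequences $(F^{n_k}(z_k)-z_k)/n_k$ with $n_k\to\infty$. We use two facts from [MZ]: the set $\rho(F)$ is compact and convex, and each of its extreme points is the rotation vector $\lim (F^n(z)-z)/n$ of some orbit.

**Theorem 1 (Main Theorem).** *There are $\alpha>0$ and a $C^{1+\alpha}$-diffeomorphism of ${\bf T}^2$, isotopic to the identity, with a lift whose rotation set is the closed unit disk.*

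For a vector field $V$ on ${\bf T}^2$, or a compactly supported one on the plane, put
$$\|V\|=\sup|V|+\sup|DV|+[DV]_\alpha ,$$
where the last term is the Hölder seminorm. By a *field* we mean a measurable, 1-periodic family $X(t,\cdot)$ of vector fields on ${\bf T}^2$ with $\sup_t\|X(t,\cdot)\|<\infty$. It generates a flow on ${\bf T}^3={\bf R}^3/{\bf Z}^3$ whose last coordinate is the time $t$. The lifted time-one map $F_X$ is a $C^{1+\alpha}$-diffeomorphism.

Let $D=[-10,10]^2$. For an embedding $\varphi$ of $D$ in the plane or the torus, let $N(\varphi)\le\infty$ be the norm of the operator $V\mapsto\varphi_*V$ on vector fields compactly supported in the interior of $D$. Then $N(\varphi\psi)\le N(\varphi)N(\psi)$. A similarity of ratio $\sigma\le1$ has $N\le\sigma^{-\alpha}$.

For $V=(v_1,v_2,t)$ with $t>0$ write $[V]=(v_1/t,v_2/t)$, and put
$$q(V)=v_1(t-v_1)-v_2^2,\qquad K=\{[V]:q(V)\ge0\}.$$
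Thus $K$ is the disk of radius $1/2$ about $(1/2,0)$. We will find $X$ with $\rho(F_X)=K$. Then $F_X^2-(1,0)$ proves Theorem 1.

**Definition 1.** A *Farey basis* is a basis $(A,B,C)$ of ${\bf Z}^3$, consisting of vectors with positive time, such that $q(aA+bB+cC)=ab-c^2$. Its *triangle* has vertices $[A],[B],[C]$.

The points $[A]$ and $[B]$ lie on $\partial K$, and the tangents at them meet at $[C]$. We start from the four Farey bases
$$\big((1,0,1),(1,\pm1,2),(2,\pm1,2)\big),\qquad \big((0,0,1),(1,\pm1,2),(0,\pm1,2)\big).$$
Their triangles fill the space between a square inscribed in $K$ and a square circumscribed about it.

In the coordinates $(a,b,c)$ of a Farey basis define, for $j,n\ge0$,
$$M_j=(j^2,1,j),\qquad C_j=(2j^2+2j,\,2,\,2j+1),\qquad \xi_n=a-nc+\lfloor n^2/4\rfloor b .$$
We call $(M_j,M_{j+1},C_j)$ the *$j$-th child* of the basis.

**Lemma 1.**

*(i) The $j$-th child is a Farey basis, with coordinate functions $(\xi_{2j+2},\,\xi_{2j},\,-\xi_{2j+1})$.*

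*(ii) If $c(V)>0$, $q(V)<0$ and $\xi_n(V)\ge0$ for all even $n$, then $\xi_{2j+1}(V)<0$ for some $j$. For this $j$, the point $[V]$ lies in the triangle of the $j$-th child.*

*(iii) The diameters of the triangles of the $k$-th generation tend to zero as $k\to\infty$. The points $[A]$ of all descendants of the four initial bases are dense in $\partial K$.*

**Proof.** Part (i) is a direct computation.

For (ii), suppose that all $\xi_n(V)$ are nonnegative. Then $b>0$, and with $s=c/b$ we get $a/b\ge\max_n(ns-\lfloor n^2/4\rfloor)$. The right side is the linear interpolation of $s^2$ between consecutive integers. Hence $q(V)\ge0$, a contradiction. The last assertion follows from (i).

For (iii), evaluating $q$ on $A/t(A)-B/t(B)$ gives $|[A]-[B]|^2=1/(t(A)t(B))$. The integer $t(A)t(B)$ increases strictly from parent to child. Finally, the arcs of the children cover the arc of the parent except for $[A]$. $\Box$

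## Section 2: Junctions and models.

For $p,p'\in{\bf R}^3$ write $p\preceq p'$ if $p'-p$ has coordinates $a\ge0$, $b\ge0$, $c\le0$. Let $\pi$ be the nearest point projection onto the cube $\Omega=[-\frac12,\frac12]^3$. For $z=(x,y)\in D$ put
$$\Phi(\tau,z)=\left(\tfrac\tau2+x+y,\ \tfrac\tau2+x-y,\ -2x\right),\qquad e^\pm(z)=\pi(\Phi(\pm10,z)).$$
Let $D_A$ be the set of $z$ for which $\Phi(10,z)$ has $|b|,|c|\le\frac12$. Define $D_B$ and $D_C$ in the same way, using the other two pairs of coordinates. These three *cores* lie in the bands $|y-5|\le1$, $|y+5|\le1$ and $|y|\le 1$ respectively, and $|x+5|\le\frac12$ on $D_C$. Put
$$s_A=(0,-10),\qquad s_B=(0,10),\qquad s_C=(10,0).$$
For $z\in D_A$, the points $\Phi(10,z)$ and $\Phi(-10,z+s_A)$ lie on a line parallel to the $a$-axis. The same holds for $B$ and $C$ with the other two axes.

Consider a flow together with a family of disjoint disks, each lying in a time slice and parametrized by $D$. A *path* follows the flow, but whenever it meets one of the disks it may jump to any point of that disk. We lift paths to ${\bf R}^3$.

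**Definition 2.** A disk $\Delta$ of the family is a *junction* for the basis $(A,B,C)$ if the following hold.

**(J1)** Suppose a path leaves a lift $\tilde\Delta$ at $z$, and next meets a lift of $\Delta$ at the point $z'$ of $\tilde\Delta+V$. Then, with $V$ written in the basis,
$$e^+(z)\preceq e^-(z')+V .$$

**(J2)** For $E\in\{A,B,C\}$ and $z\in D_E$, the orbit of $z$ reaches the point $z+s_E$ of $\tilde\Delta+E$ without meeting any disk on the way. We call these arcs the *exact connections*.

**Proposition 1.** *There is a field with four junctions, one for each initial basis. If a path has a rotation vector $\omega$ and meets one of these junctions only finitely often, then $c(\omega,1)\le0$ in the basis of that junction.*

**Proof.** For each basis take a point $o\in{\bf T}^3$ and the three closed lines through $o$ in the directions $A,B,C$. For generic base points the four bouquets are disjoint, and no coordinate of one base point relative to another is an integer in any of the bases. Near $o$ use the coordinates
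$$o+\varepsilon\big(aA/t(A)+bB/t(B)+cC/t(C)\big),$$
in which $a+b+c$ measures time.

Let $\Delta=\Phi(\{0\}\times D)$. On $\Phi([-10,10]\times D)$ let the orbits be the lines $\Phi(\cdot,z)$. From $\tau=10$ on, let the orbits of $D_E$ run straight in the direction $E$, until they reach the translate by $E$ of the plane $\tau=-10$. For small $\varepsilon$ these prescriptions are compatible, and they give (J2). Extend them by a partition of unity on each time slice, using the center of $K$ as the velocity outside small neighborhoods.

Fix one basis. All velocities have $a,b\ge0$. They also have $c\le0$, except near the orbits from its own core $D_C$, and there $c$ stays outside the translates of the slab $|c|\le\frac12$. Extend each coordinate of $\pi$ to a staircase function, constant between the translates of its slab. The resulting map is $\preceq$-monotone along orbits, and constant on the other three disks. This gives (J1) and the last assertion. $\Box$

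To *insert* a compactly supported diffeomorphism $\Psi$ of $D$ at $\Delta$ means that an orbit arriving at $z$ continues from $\Psi(z)$. For now this is instantaneous. In Section 4 we will achieve the same effect by a small change of the field.

**Definition 3.** A *model* is a $C^{1+\alpha}$ vector field $Y$ on $\Omega$ with $Y_a+Y_b+Y_c>0$, together with a compact subset $\Gamma$ of the open faces, invariant under the identification of opposite faces. We require:

- near $\Gamma$, the field $Y$ is a positive multiple of the coordinate vector normal to the face;
- near $\partial\Omega$, its components are nonnegative;
- near the $a$-faces and the $b$-faces, $Y_c=0$.

Repeat the model periodically in ${\bf R}^3$. A *model path* follows $Y$, except that on the faces, outside $\Gamma$, it may also move or jump monotonically for $\preceq$.

**Lemma 2.** *Every model determines a diffeomorphism $\Psi$ of $D$, generated by a compactly supported time-dependent $C^{1+\alpha}$ vector field, with the following property. After $\Psi$ is inserted at a junction $\Delta$, each path between two visits to $\Delta$, making no jumps in $\Delta$, is represented by a model path with the same displacement up to a bounded error. Each crossing of $\Gamma$ corresponds to an exact connection followed by a passage through $\Delta$.*

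**Proof.** Extend $Y$ to the slab $|a+b+c|\le10$ by a partition of unity, subject to three conditions:

- outside $\Omega$ its components are nonnegative, and $Y_c=0$ where $|c|\le\frac12$;
- it is normal to the face on the normal half-lines issuing from $\Gamma$;
- it is tangent to the lines $\Phi(\cdot,z)$ for $z$ outside a compact subset of the interior of $D$.

Normalize it so that $\tau=a+b+c$ grows at unit speed, and let $\Psi$ be its flow from $\tau=-10$ to $\tau=10$ in the coordinate $z$.

Represent a passage from $z$ to $\Psi(z)$ by the image of the corresponding orbit under $\pi$. This curve runs from $e^-(z)$ to $e^+(\Psi(z))$, and it is monotone while the orbit is outside $\Omega$. By (J1), successive curves are joined by monotone jumps.

An orbit leaving $\Omega$ through $\Gamma$ follows a normal half-line to a core. By (J2) it comes back at the same point of the opposite face. Since exact connections meet no other disk, no other path arrives at such a point. Thus the jumps begin and end outside $\Gamma$. $\Box$

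## Section 3: Splitting a junction.

This section is devoted to the proof of the following proposition. We identify the junction $\Delta$ with $D$.

**Proposition 2.** *There are $\alpha_0>0$, a model of class $C^{1+\alpha_0}$ with diffeomorphism $\Psi$, and smooth embeddings $\psi_j:D\to D_B+s_B$, $j\ge0$, with disjoint images and the following properties. Insert $\Psi$ at any junction $\Delta$, and replace $\Delta$ in the family by the disks $\psi_j(D)$, with jumps taking place just before $\Psi$ is applied. Then:*

*(a) $\psi_j(D)$ is a junction for the $j$-th child. Its exact connections of class $M_{j+1}$ pass through $\Delta$ at least twice between their endpoints.*

*(b) There is a closed orbit of class $A$ which meets no disk of the family.*

*(c) Suppose a path has rotation vector $\omega$ and meets $\Delta$ infinitely often. Then $\xi_n(\omega,1)\ge0$ for all even $n$. Also $\xi_{2j+1}(\omega,1)\ge0$, unless the path meets $\psi_j(D)$ infinitely often.*

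*(d) There is a constant $L$ such that for large $j$ the disk $\psi_j(D)$ sweeps out, along exact connections of $\Delta$, a flow box crossing $\Delta$ in at least $j/L$ disks whose transported charts $\psi_j^l$ satisfy $N(\psi_j^l)\le Lj^{3/8}$ for all $\alpha\le\alpha_0$. These flow boxes are pairwise disjoint and contain no other disk of the family.*

We first describe the model as a discrete system, and then realize it by a vector field.

**Step 1. Cells and potentials.** Take a smooth periodic function $\chi(a)\ge0$ with integral one, vanishing exactly on short intervals around the $a$-faces. Call these intervals the *walls*. The *phase* $x$ is the primitive of $\chi$ which takes values in $-\frac1{16}+{\bf Z}$ on the walls.

The *height* $\kappa$ is an increasing coordinate taking a short interval $[b_0,b_*)\subset(-\frac12,\frac12)$ onto $[-1,\infty)$. It will be specified in Step 4. *Cell* $k$ is the set $k\le\kappa<k+1$, and its *middle* is $[k+\frac14,k+\frac12]$. Points below cell $0$ are counted in cell $0$, and points with $b\ge b_*$ in cell $\infty$.

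Each period in $c$ contains eight disjoint intervals, the *gates*, separated by *stages*. The *clock* $\ell\in{\bf Z}$ increases by one at the far end of each gate. The $c$-faces lie in stages with $\ell\not\equiv0 \pmod 4$.

The step from cell $k$ to cell $k+1$ is given a *type* $i(k)$. There are eight steps of each type:

- type $0$: $\ k=0,\dots,5,\ 8,\ 9$;
- type $i\ge1$: $\ k=8i-2,\ 8i-1,\ 8i+2,\dots,8i+5,\ 8i+8,\ 8i+9$.

At a point in cell $k$ of the $m$-th period in $b$, define
$$u_n=x-\frac{n\ell}8+\Big\lfloor\frac{n^2}4\Big\rfloor m+\frac18\sum_{k'<k}\big(n-2i(k')-1\big)_+ .$$
For $k=\infty$ the last term equals $\lfloor n^2/4\rfloor$. Hence $u_n$ is nondecreasing for $\preceq$, and a lattice translation $V$ adds $\xi_n(V)$ to it.

**Step 2. Routes.** We use four kinds of moves.

- An *ordinary move* passes a gate, crosses one step, of type $i$ say, and adds $(2i+1)/8$ to the phase.
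- A *double move* passes a gate, crosses two steps of the same type $j$, and adds $2j/8$ to the phase.
- A *skip* raises the cell without changing the phase or the clock.
- A *wrap* takes place in a stage with $\ell\equiv0\pmod4$, at a phase near an integer. It leads from any cell $k\ge2$ to the middle of cell $0$ in the next $b$-period.

The $j$-th child has three kinds of *laps*, called $P$, $Q$ and $S$. Each starts in cell $0$ at clock $0$ and phase $0$, and ends with a wrap. For $j\ge1$ a lap makes ordinary moves up to cell $8j-2$ and continues as in the table. Entries are cells. Both cells and clocks are measured from $8j$, and arrows are skips.

| clock | −2 | −1 | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $P$ | −2→0 | 1 | 2 | | | | | | | | |
| $S$ | −2 | 0 | 1 | 2 | 4 | 6→8 | 10 | | | | |
| $Q$ | −2 | −1 | 0 | 1 | 2 | 3 | 4 | 5 | 6→8 | 9 | 10 |

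For $j=0$ the laps, from clock $0$ on, are
$$P:\ 0\to2;\qquad S:\ 0,\,2,\,4,\,6\to8,\,10;\qquad Q:\ 0,1,\dots,5,\,6\to8,\,9,\,10 .$$

The ordinary moves of $P$ cross exactly the steps of type less than $j$. So $P$ has class $M_j$, and likewise $Q$ has class $M_{j+1}$. The lap $S$ has the same ordinary moves as $P$, and four double moves. Its displacement is therefore $(j^2+j,\,1,\,j+\frac12)$. Two consecutive laps $S$, the second starting at a clock $\equiv4\pmod8$, have class $C_j$. These are the three *routes* of the child.

Inspection of the table gives two facts.

**(R1)** At clocks divisible by $4$, the phase modulo one is $0$ at the beginning and the end of a lap. At the other such clocks it is $\frac12$ or $\frac18$.

**(R2)** At each clock modulo $8$, the four laps of one child occupy different cells and do not overtake one another, with two exceptions. The laps $P$, $Q$ and the first $S$ travel together up to their first entry in the table (for $j=0$, they start together), and leave it in the order $Q<S<P$. The second $S$ and $Q$ end in the same cell, with $S$ arriving from below.

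**Step 3. The gate maps.** Different children will be kept apart by their phases. Put
$$x_j=\frac1{100(j+1)},\qquad \delta_j=\frac1{1000(j+2)^2},\qquad \varepsilon_j=\frac{\delta_j}{100}.$$
The *$j$-th strip* is the set of phases within $2\delta_j$ of $x_j+\frac18{\bf Z}$. Its *core* is the set within $\delta_j$. The strips are disjoint and miss the walls. The routes of the $j$-th child are shifted in phase by $x_j$.

The wrap preserves the phase. It acts on $b$ by a fixed smooth increasing embedding of the closed interval from height $2$ to $b_*$ into the middle of cell $0$.

Each gate acts on the cylinder $(x,\kappa)$ by the composition $G_\ell$ of four maps, in the following order.

*(1) The shift* $\kappa\mapsto\kappa+1$.

*(2) The lifts.* Suppose a lap makes a double move from cell $k$ at this gate. We apply an upward diffeomorphism of $\kappa$, supported in $(k+\frac53,k+\frac94)$, which carries a band at the top of cell $k+1$ to a band at the bottom of cell $k+2$.

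*(3) The waiting.* We add $T(\kappa)$ to the phase. Here $T$ is smooth and $T\ge(2i(k-1)+1)/8$ on cell $k$, with equality except very near the ends of the cell. Then, on each lifted band, we give a *credit*: a backward motion of the phase by at most $\frac18$. It is supported at heights which the lift has brought up from the cell below.

*(4) The strip maps.* The map of the $j$-th child is supported in its strip, in the cells from $8j-2$ (or $0$) to $8j+10$. It never lowers the cell or the phase, and on the core it commutes with small translations of the phase. It performs the skips. It also places each lap in the middle of its cell, or in the top band if a double move comes next. By (R2), an increasing map of $\kappa$ can do this for all laps of the child at once. For $j=0$, the strip map at the beginning of a lap is performed in the stage, just after the wrap.

Where the laps separate, the strip map first does the following.

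- It stretches a small interval of heights, containing those at which the three routes come back from the wrap, onto a fixed interval in the middle of the cell. We call this the *extraction*.
- At this moment we mark a rectangle $\Delta_j$, parametrized by $(x,y)\in D$. Its phase is that of the route plus $\varepsilon_jx$, and its height is an increasing affine function of $y$.
- It advances the phase by $\varepsilon_jr(y)$, where $0\le r\le22$. We take $r=0$ within distance $1$ of $\{-5,0,5\}$, and $r=22$ beyond distance $2$.
- It sends the bands $|y-5|\le2$, $|y|\le2$ and $|y+5|\le2$ along the laps $P$, $S$ and $Q$ respectively.

The three routes come back in the order $P<S<Q$, the reverse of the order in which they left. So we can choose the extraction in such a way that the bands return shifted in $y$ by $-10$, $0$ and $10$. We also arrange that all of $\Delta_j$ comes from the wrap. Between the two laps $S$, a second extraction puts the band back where the first lap had it. For $j\ge1$, all choices other than the extractions are copies of those for $j=1$.

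It remains to specify the credits. Let $s\in{\bf R}/{\bf Z}$ be the value of $u_{2j+1}$ minus its value at the center of $\Delta_j$. On the route of class $C_j$, the eight double moves must take the central point of the core $D_C$ from $s=-5\varepsilon_j$ to $s=-1+5\varepsilon_j$. We give a credit of $\frac18$ seven times, and $\frac18-10\varepsilon_j$ the last time.

Each credit is the flow of
$$\dot s_0(\tau)\,\phi\big(|\sin\pi s|/|\sin\pi s_0(\tau)|\big)\,\partial_s,$$
multiplied by a cutoff in $\kappa$. Here $s_0(\tau)$ is the monotone motion of the central point, and $\phi$ takes values in $[0,1]$, vanishes below $\frac14$ and equals one above $\frac34$. Thus the core gets the full credit, no point gets more, and the levels $|s|\le\varepsilon_j$ are fixed.

**Step 4. The vector field.** Let $z\in[0,3]$ be an affine coordinate on a gate. We first construct a $C^{1+\alpha_0}$ field $Z$ in the variables $(x,b,z)$, with $Z_x,Z_z\ge0$, whose passage map is $G_\ell$.

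Put $\beta=((b_*-b)_+/h)^4$, with $h>0$ small. On $1\le z\le2$ consider
$$Z^0=\lambda(z)\,\partial_x+\big(\gamma(z)+\beta\,\theta(z)\big)\,\partial_z .$$
The three functions are smooth and nonnegative. The function $\gamma$ vanishes exactly on an interior interval $I$ and equals one near the ends. The function $\theta$ equals one on $I$ and has compact support in $(1,2)$. The function $\lambda$ is positive on $(1,2)$, flat at the ends, and equal to one on the support of $\theta$.

A passage adds to the phase the amount
$$W(\beta)=\int\frac{\lambda\,dz}{\gamma+\beta\theta}.$$
Differentiating under the integral gives $W\asymp\beta^{-1}$, $-W'\asymp\beta^{-2}$ and $|W^{(k)}|\lesssim\beta^{-1-k}$. We define $\kappa=32W$ for small $\beta$, and extend it to a coordinate on an interval of length $h$. Then
$$\beta\asymp\kappa^{-1},\qquad \frac{d\kappa}{db}\asymp\kappa^{5/4},\qquad \Big|\frac{d^k\kappa}{db^k}\Big|\lesssim\kappa^{1+k/4},$$
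and $T-W$ is bounded, together with its derivatives in $\kappa$.

Fix a large integer $k_0$, and call a child *deep* if $8j-2>k_0+1$. On $0\le z\le1$ we perform the shift, followed by the lifts of the children that are not deep. The field $\partial_\kappa$ is $O((b_*-b)^5)$ and extends by zero to a $C^2$ field. On $2\le z\le3$ we perform the strip maps of the same children. These are finitely many smooth motions, each vertical or forward.

On $1\le z\le2$, at heights below $k_0+\frac14$, we perform the waiting and the credits. Their total is nonnegative, so this can be done with $Z_x\ge0$, and with $Z_x>0$ in the interior wherever the total is positive.

Above $k_0+\frac12$ we perturb $Z^0$. What has to be done there is a diffeomorphism $H$, followed by the twist $x\mapsto x+\kappa/32$ which $Z^0$ provides.

**Claim 1.** *The map $H$ is generated by a time-dependent field $V_z$, $z\in I$, which at height $\kappa$ is $O(\log^2\kappa)$ together with its first derivatives in $(x,\kappa,z)$. Its second derivatives are bounded by a power of $\kappa$.*

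**Proof of Claim 1.** At each height only boundedly many factors act, so we may treat them one at a time. Conjugation by the twist preserves the bounds. The lifts and the shear by $T-W$ have bounded derivatives.

For a credit, choose the motion with $|\dot s_0|\lesssim|\sin\pi s_0|\log(1/\varepsilon_j)$, and with the corresponding bound on $\ddot s_0$. The formula in Step 3 then gives the estimates.

For a strip map, take a fixed $\frac18$-periodic vector field on the phase circle which is linear and expanding near $\frac18{\bf Z}$. Translate it by $x_j$ and cut it off in $\kappa$. In time $O(\log j)$ its flow expands the $j$-th strip to a fixed width. After conjugation by this flow, the strip map no longer depends on $j$, apart from the extraction.

The wrap contracts the cells near $8j$ by a factor comparable to $j^{-5/4}$, with bounded nonlinearity. So an extraction is a linear expansion in $\kappa$, lasting a time $O(\log j)$, followed by a map from a bounded family. Rescaling time proves the claim. $\Box$

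In this isotopy we leave a *pause*, of a length independent of $j$, at the moment when $\Delta_j$ is marked. Because of the conjugation, $\Delta_j$ is then a parallelogram of fixed size.

Over $I$, let $\hat x$ be the phase minus the amount that $Z^0$ has added to it so far at the current height. This amount has bounded derivatives in $\kappa$. In the coordinates $(\hat x,\kappa,z)$ we take the direction of $\partial_z+V_z$, normalized by $Z_x=1$. This gives
$$Z_z=\frac{\beta}{1+\beta w},\qquad Z_b=\frac{\beta V^\kappa}{(1+\beta w)\,d\kappa/db},$$
where $w$ is a combination of the components of $V$ with bounded coefficients. For large $k_0$ the denominators are positive.

The difference $Z-Z^0$ is $O(\kappa^{-2}\log^2\kappa)$. A derivative in $(x,b,z)$ costs at most a factor $\kappa^{5/4}$, so the first derivatives are $O(\kappa^{-3/4}\log^2\kappa)$. The second derivatives are bounded by a power of $\kappa$. By interpolation, $Z-Z^0$ extends by zero across $b=b_*$ as a $C^{1+\alpha_0}$ field, for some $0<\alpha_0\le\frac1{10}$.

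At heights between $k_0+\frac14$ and $k_0+\frac12$, both prescriptions are horizontal, independent of $x$, and add the same amount to the phase. There we interpolate the slopes $dx/dz$. This completes $Z$.

In the gate we now put
$$Y=Z_x\,\partial_a+\chi(a)\,(Z_b\,\partial_b+Z_z\,\partial_z).$$
Off the walls, $Y$ has the same orbits as $Z$. It crosses a wall in the direction $\partial_a$ wherever $Z_x>0$. Near its zeros we add a positive multiple of $\partial_a$, supported away from the routes. This is possible because the routes meet the walls only where $Z_x>0$, and near the ends of the three parts of a gate their phases lie near the strips.

At the bottom of the gate the vertical motion does not depend on $x$. We taper $Y$ to $\partial_a$ along the orbits entering at heights between $0$ and $\frac18$. We also taper it above $b_*$, where no orbit gets through. On the rest of the $c$-range of the gate, $Y=\partial_a$. The only effect of these alterations on a passage is extra waiting, and there is none on the routes.

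In the stages we prescribe $Y=\partial_c$ along the routes, except for the wraps and the strip maps of child $0$. For the wrap, use a planar band in the variables $(b,c)$, at the phases within $\frac1{50}$ of an integer. It collects the heights from $2$ up to $b_*$, turns upward, drifts slowly back in $c$, crosses the $b$-face normally, and turns into the middle of cell $0$. Thus it lands before its own entrance, and the strip maps of child $0$ are placed in between. By (R1), the wrap takes exactly the laps that are ending.

We extend these flow boxes by a partition of unity, with $\partial_a$ as the background. In the stages the phase then never decreases. Neither does $b$, except within a cell during the strip maps of child $0$. For small $h$ we have $Y_a+Y_b+Y_c>0$.

Let $\Gamma$ consist of the parts of the $a$-faces lying in the gates, and compact sets containing the other crossings of faces by the routes. This is our model.

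Follow $\Delta_j$ backward along the common part of the routes to the $b$-face. The corresponding disk in $D_B+s_B$ defines $\psi_j$. These flow boxes are disjoint, since their phases lie in different strips. So a jump in $\psi_j(D)$ is the same thing as a jump in $\Delta_j$.

**Step 5. The inequalities.** We evaluate $u_n$ outside the gates, and also on the disks $\Delta_j$, where the current gate is counted as passed. Since the gates meet the faces only in $\Gamma$, a model path can enter a gate only through its entrance.

**Claim 2.** *Along a model path, $u_n$ is nondecreasing, with two exceptions:*

*(i) a jump in $\Delta_m$ changes it within distance $10\varepsilon_m$ of a point of $x_m+\frac18{\bf Z}$;*

*(ii) for $n=2j+1$, it may decrease under the credits of the $j$-th child, but these do not cross the levels $|s|\le\varepsilon_j$.*

**Proof of Claim 2.** Monotone jumps, the stages, the strip maps and extra waiting do not decrease $u_n$.

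Consider the maps (1)–(3) of a gate, before the credit. Let $i$ be the type of the last step crossed. Then $u_n$ changes by at least
$$\tfrac18\big(2i+1-n+(n-2i-1)_+\big)\ge0 .$$
An orbit that receives a credit of the $j$-th child has crossed two steps of type $j$. Its total change is at least
$$\tfrac18\big(2j-n+2(n-2j-1)_+\big),$$
which is negative only for $n=2j+1$. In that case we use the first estimate and the construction of the credit. Finally, on $\Delta_m$ the function $u_n$ differs from the phase by a multiple of $\frac18$. $\Box$

**Proof of Proposition 2.** (a) Condition (J2) holds by the construction of the routes. Indeed, the two laps $S$ return the core $D_C$ with a net shift of $10$ in $x$, and the other two routes return with none. The route $Q$ crosses $(j+1)^2+1+(j+1)\ge3$ faces, which gives the second assertion.

For (J1), consider a path from $z=(x,y)$ in $\Delta_j$ to its next visit, at $z'=(x',y')$ in $\Delta_j+V$. Write $V=(V_a,V_b,V_c)$ in the basis of the child. Measure each $u_n$ from its value at the center of $\Delta_j$. By Lemma 1(i), the path takes
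$$u_{2j+2}\ \text{ from }\ \varepsilon_jx\ \text{ to }\ \varepsilon_jx'+V_a,$$
$$u_{2j}\ \text{ from }\ \varepsilon_jx\ \text{ to }\ \varepsilon_jx'+V_b,$$
$$u_{2j+1}\ \text{ from }\ \varepsilon_jx\ \text{ to }\ \varepsilon_jx'-V_c .$$
By Claim 2, $u_{2j+1}$ never crosses downward a level within $\varepsilon_j/4$ of an integer. This is the $c$-component of (J1).

For the other two components, suppose first that $y$ lies in one of the three bands. Compare the path with the route of that band, and count any missing credit as extra waiting. As long as the total extra waiting $\varepsilon_jr$ satisfies $r\le21$, the phase stays in the core of the strip, so the path follows the heights of the route. Hence there are two possibilities.

*The path returns along the route.* Then $V$ is one of the three basis vectors $E$ of the child, and $z'=z+s_E+(r,0)$ with $r\ge0$. Each of the components $a$ and $b$ of (J1) holds either because the corresponding coordinate of $V$ is $1$, or because that coordinate of $\Phi(-10,z')$ exceeds the same coordinate of $\Phi(10,z)$ by $r$.

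*At some moment both $u_{2j}$ and $u_{2j+2}$ exceed $10\varepsilon_j$.* This happens if $r>21$, and also if the path completes the route but passes ahead of $\Delta_j$. By Claim 2 neither function can cross downward the levels between $10\varepsilon_j$ and $\delta_j$. Therefore $V_a,V_b\ge1$, and (J1) follows because the cube has side one.

If $y$ lies in none of the bands, the push by $22\varepsilon_j$ puts us in the second case at once.

(b) The points with $b=b_*$ and $z\in I$ lie on closed orbits of $Y$ parallel to $\partial_a$. These cross the faces in $\Gamma$ and miss the routes.

(c) If the model path eventually stays in one gate, then $\omega=[A]$ and all $\xi_n(A)=1$. Otherwise apply Claim 2 to a level which is not affected by its exceptions, and to the integer translates of that level. It shows that $u_n$ is bounded below, for $n$ even, and also for $n=2j+1$ once the path has stopped meeting $\Delta_j$. Since $u_n-\xi_n$ is bounded, (c) follows.

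(d) Use the flow box from $\psi_j(D)$ to the end of the pause. During the pause $Z=\partial_x+\beta\partial_z$ with $\beta\asymp1/j$, so the number of crossings of the $a$-face is comparable to $j$.

At each crossing, $z$ equals $\beta$ times the difference between an affine function of $\hat x$ and a function of $\kappa$ with bounded derivatives, up to a constant. By the estimates on $\kappa(b)$, the chart $(\hat x,\kappa)\mapsto(z,b)$ is, up to a translation, of the form $\Lambda\varphi$. Here $\Lambda={\rm diag}(j^{-1},j^{-5/4})$, and $\varphi$ belongs to a $C^3$-bounded family of embeddings with uniformly bounded inverses. The identification of the face with part of $D$ is affine. Consequently
$$N(\psi_j^l)\lesssim\|\Lambda\|\,\|\Lambda^{-1}\|^{1+\alpha}=j^{1/4+5\alpha/4}\le j^{3/8}.\qquad\Box$$

## Section 4: A diffeomorphism of the torus from the junctions.

A *corridor* of a junction is an embedded flow box $\{\varphi_t(D)\}_{t\in J}$, where $J$ is an interval of time, the charts $\varphi_t$ are carried by the flow, and one of the slices is the junction. We assume that different junctions have disjoint corridors. Then a junction can be slid along its corridor without affecting (J1) and (J2). The *capacity* of the corridor is
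$$\mathcal C=\int_J\frac{dt}{N(\varphi_t)} .$$

**Lemma 3.** *Let a diffeomorphism of $D$ be generated by a compactly supported field $V_s$, $0\le s\le1$. It can be inserted by a change of the field $X$ which is supported in the corridor and has norm at most $\sup_s\|V_s\|/\mathcal C$.*

**Proof.** Let $s(t)$ increase from $0$ to $1$ with $s'(t)=1/(\mathcal C\,N(\varphi_t))$. Add $s'(t)\,\varphi_{t*}V_{s(t)}$ to $X$. $\Box$

The next lemma shows that capacities can be made to grow.

**Lemma 4.** *There are $\alpha>0$ and a constant $L'$ with the following property. Given a junction with a corridor of capacity $\mathcal C$, we can replace it by its children, and finitely many of these by their own children, through a change of the field which is supported in the corridor and has norm at most $L'/\mathcal C$. The resulting junctions have disjoint corridors, each of capacity at least $2\mathcal C$.*

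**Proof.** By Proposition 2(d), for all large $j$ the $j$-th child has a flow box whose crossings of $\Delta$ satisfy
$$\sum_l 1/N(\psi_j^l)\ge3 ,$$
uniformly in $\alpha\le\alpha_0$. Split each of the finitely many remaining children once more. This amounts to inserting at $\Delta$ the map
$$\bar\Psi=\Psi\circ\prod_j\psi_j\Psi\psi_j^{-1},$$
where the product is over those children. Since $N(\psi_j\psi_{j'}^l)\le N(\psi_j)N(\psi_{j'}^l)$, all but finitely many of the grandchildren also have flow boxes with sum at least $3$.

Consider one of the remaining grandchildren. Its disk $\psi_j\psi_{j'}(D)$ lies in $\psi_j(D_B+s_B)$. So it consists of endpoints of exact connections of class $M_{j+1}$ of the $j$-th child. By Proposition 2(a), following it backward gives a flow box with three crossings of $\Delta$.

All the flow boxes we have chosen are disjoint. The finitely many crossings of the last kind are closed disks, disjoint from the closure of the union of all other chosen crossings. Hence there is a smooth diffeomorphism $R$, isotopic to the identity within small neighborhoods of these disks, such that $R\psi$ is a similarity for each of their charts $\psi$. Choose $\alpha\le\alpha_0$ so small that $N(R\psi)\le1.1$ for all of them. Now every chosen flow box has
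$$\sum 1/N(R\psi)\ge2.7 ,$$
the sum being over its chosen crossings. The maps $\bar\Psi$, $R$ and the number $\alpha$ depend only on the model.

Divide the given corridor into three consecutive parts, with capacities $0.1\,\mathcal C$, $0.8\,\mathcal C$ and $0.1\,\mathcal C$. By Lemma 3, insert $R$ in the first part and $\bar\Psi R^{-1}$ in the third. The total passage map is $\bar\Psi$, and the change has norm at most $L'/\mathcal C$.

Take the chosen flow boxes as the new corridors, including the whole middle part at each chosen crossing. There their charts are $\varphi_tR\psi$. So each has capacity at least $0.8\cdot2.7\,\mathcal C\ge2\mathcal C$. $\Box$

**Proof of Theorem 1.** Start with the field $X_0$ of Proposition 1. The boxes $\Phi([-10,10]\times D)$ are corridors, with capacities at least some $\mathcal C_0>0$.

Obtain $X_{k+1}$ from $X_k$ by applying Lemma 4 to all junctions simultaneously. From the point of view of one junction, the changes made in the other corridors are just jumps in their disks, so Proposition 2 applies. New corridors with different parents are disjoint, because exact connections meet no other disk.

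The junctions of $X_k$ have capacity at least $2^k\mathcal C_0$. The changes made at one step have disjoint supports, so the norm of their sum is at most a fixed multiple of $L'/(2^k\mathcal C_0)$. Thus $X_k$ converges to a field $X$, and $F_X$ is the lift of a $C^{1+\alpha}$-diffeomorphism isotopic to the identity.

By Proposition 2(b), every basis that occurs contributes a closed orbit of class $A$. This orbit misses all later corridors, so it is an orbit of $X$. By Lemma 1(iii) and convexity, $K\subset\rho(F_X)$.

Suppose that $\rho(F_X)\ne K$. Then some extreme point $\omega$ lies outside $K$, and it is the rotation vector of an orbit of $X$. At every stage of the construction, this orbit agrees outside the corridors with a path, since all later changes take place inside them.

As $\omega$ is outside the inscribed square, $c(\omega,1)>0$ for one of the initial bases. By Proposition 1 the orbit meets the junction of that basis infinitely often.

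Now suppose that $c(\omega,1)>0$ for some basis, and that the orbit meets its junction infinitely often. By Proposition 2(c) and Lemma 1(ii), there is a child whose triangle contains $\omega$ and for which $\xi_{2j+1}(\omega,1)<0$. By Proposition 2(c) again, the orbit meets the junction of this child infinitely often. The third coordinate of $(\omega,1)$ in the child's basis is positive, so the argument can be repeated.

Thus $\omega$ lies in triangles of all generations. Their diameters tend to zero and each has a vertex on $\partial K$, so $\omega\in K$. This contradiction shows that $\rho(F_X)=K$. $\Box$

**Remark 1.** Passing to iterates and finite covers, and changing lifts, realizes every image of the unit disk under an invertible affine map with rational coefficients, in the same regularity.

**Remark 2.** The exponent $\alpha$ has to be small for two reasons: the interpolation in Step 4, and the ratios of the similarities in Lemma 4. Our argument does not decide whether the disk is the rotation set of a $C^2$-diffeomorphism.
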